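# Compressed sensing with a constant fraction of gross errors: sharp sample sizes for bounded designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider recovering a $q$-sparse vector in $\mathbb R^p$ from $n$ bounded isotropic measurements when a fixed fraction of them are wrong. Without errors, $n\asymp q\log p$ suffices. Li (2013) proved that $\ell_1$-penalized median regression succeeds with $n\asymp q\log^2p$ when the signal and the errors have random signs, and asked whether the random signs and the second logarithm can be removed. We answer both questions in the negative and determine the correct orders. (1) When $p\ge q^5$, this program has sample complexity $q\log q\log p$ for random signs and $q^2\log p$ for arbitrary signs. (2) Over all estimators, the sample complexity for arbitrary signs is $q\log q\log(p/q)$. (3) Algorithms making polynomially many statistical queries need $n\gtrsim q^2$. The upper bounds allow any corruption fraction below one half and adversarial error values. We also prove a local oracle property through the convex-differencing method for nonconvex penalized quantile regression. The minimax upper bound rests on a restricted isometry estimate with a single factor $\log q$.

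*AMS subject classifications.* Primary 62J07, 94A12; secondary 62G35, 68Q17.

*Key words.* Bounded design, compressed sensing, gross errors, median regression, nonconvex penalty, restricted isometry.

## 1. Introduction

This article concerns sparse regression in which many responses are unreliable. We observe $(Y_i,x_i)$, $i=1,\dots,n$, where
$$
Y_i=x_i'\beta_0+\varepsilon_i \tag{1.1}
$$
and $\beta_0\in\mathbb R^p$ has $q$ nonzero components. The $x_i$ are independent copies of a vector $x$ with $Exx'=I_p$ and $\|x\|_\infty^2\le\mu$. Most of the errors are zero. The others, a constant fraction of the sample, have unknown locations and arbitrary sizes.

The model is important for two reasons. First, bounded isotropic designs are the standard description of structured sensing, including random sampling in trigonometric and Walsh–Hadamard bases. Saturation and sensor failure produce gross errors in such systems. Second, bounded covariates are a routine assumption in high dimensional quantile regression. For such covariates, the restricted nonlinear impact condition of Belloni and Chernozhukov (2011) leads to the requirement $n\gtrsim q^2\log p$. Least squares has no such requirement, and it is natural to ask whether robustness must have this cost.

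For clean data, basis pursuit recovers any fixed $\beta_0$ once $n\gtrsim\mu q\log p$ [Candès and Plan (2011)]. With gross errors, the closest earlier result is Theorem 1.2 of Li (2013). It shows that $\ell_1$-penalized median regression, which we call the Lasso, is exact if $n\gtrsim\mu q\log^2p$, the corrupted fraction is at most $c/\mu$, and both signal and errors have independent random signs. Li posed three open problems. The first is whether the theorem holds for fixed signs. The third is whether the additional logarithm can be removed.

We settle these two problems and find the minimax sample size. The table gives worst-case orders for bounded $\mu$, a fixed corruption fraction in $(0,1/2)$, a fixed success probability and $p\ge q^5$.

| Method | Signs of $\beta_0$ | Sample size | Theorems |
|---|---|---|---|
| Lasso, best tuning | random | $\asymp q\log q\log p$ | 3.2, 3.3 |
| Lasso, best tuning | arbitrary | $\asymp q^2\log p$ | 3.2, 3.3 |
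| Best estimator | arbitrary | $\asymp q\log q\log(p/q)$ | 4.1, 4.2 |
| Polynomially many statistical queries | arbitrary | $\gtrsim q^2$ | 4.3 |

For nonconvex penalties (Theorem 3.1), we use the method of Sherwood and Wang (2016), which builds on Tao and An (1997) and Wang, Wu and Li (2012). They write a nonconvex penalized quantile objective as a Lasso objective minus a smooth convex function. They then verify optimality of the oracle estimator by treating active and inactive directions separately. On the active set, the subtracted function cancels the Lasso subgradient $\lambda\operatorname{sgn}(\beta_0)$.

We show that, with this cancellation, the verification succeeds in model (1.1) at the clean-data sample size. The whole additional cost of the Lasso therefore comes from the uncancelled term, which we bound from both sides. To control the loss, we use Rademacher contraction followed by projection on the active covariates. This combination comes from the theory of $L_1$ embeddings [Talagrand (1990); Cohen and Peng (2015)].

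Much of the literature on corrupted sensing assumes Gaussian or sub-Gaussian designs; see Li (2013, Theorem 1.1) and Karmalkar and Price (2019). For subsampled orthogonal matrices, Nguyen and Tran (2013) need random signal signs and $n\gtrsim\mu^2q\log^2p$. Adcock et al. (2018) allow arbitrary signals, but their sample size includes the product of $q$ and the number of errors. Chen and De (2020) recover Fourier-sparse functions under random outliers from a number of samples polynomial in $q$. Quadratic computational gaps are known for sparse regression with contaminated covariates [Brennan and Bresler (2020)]. In our lower bounds the covariates are clean and their law is known.

Section 2 studies the loss around the oracle estimator. Section 3 treats penalized estimators and answers Li's questions. Section 4 gives the minimax and computational results, and Section 5 discusses what remains open. Proofs are collected in the Appendix.

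## 2. Median regression with gross errors and a known active set

### 2.1. Oracle estimator

Let $A=\{j:\beta_{0j}\ne0\}$, with $|A|=q\ge1$, and let $\sigma=\operatorname{sgn}(\beta_0)$. For $h\in\mathbb R^p$, the vector $h_A$ agrees with $h$ on $A$ and is zero elsewhere. Put
$$
L_n(\beta)=n^{-1}\sum_{i=1}^n|Y_i-x_i'\beta|,\qquad \|h\|_x=E|x'h|.
$$
The oracle estimator minimizes $L_n$ over vectors supported on $A$.

### 2.2. Theoretical properties

We work under the following conditions.

**Condition 1** (Covariates). The $x_i$ are independent copies of $x$, with $Exx'=I_p$ and $\|x\|_\infty^2\le\mu$. Here $p\ge2$ and $1\le\mu\le p$.

**Condition 2** (Errors). There is a fixed, unknown set $O$ with $|O|\le(1/2-\gamma)n$, where $0<\gamma\le1/2$, such that $\varepsilon_i=0$ for $i\notin O$. The errors on $O$ may depend arbitrarily on the design and on $\beta_0$.

Condition 1 contains no small-ball assumption, so $\|h\|_x$ can be as small as $\|h\|_2/\sqrt q$ for a $q$-sparse $h$, even when $\mu=1$. Condition 2 covers a random set $O$ independent of the design, by conditioning.

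Throughout, $D\ge1$ is fixed, and $C$ and $C_0$ denote sufficiently large constants depending only on $D$. Set $\lambda_0=C_0\sqrt{\log p/n}$.

**Theorem 2.1.** *Suppose Conditions 1 and 2 hold and $\gamma^2n\ge C\mu q\log p$. With probability at least $1-p^{-D}$,*
$$
L_n(\beta_0+h)-L_n(\beta_0)\ge\gamma\|h\|_x-\lambda_0\|h_{A^c}\|_1\qquad\text{for all }h\in\mathbb R^p. \tag{2.1}
$$
*In particular, the oracle estimator equals $\beta_0$.*

The usual contraction bound subtracts $\lambda_0\|h\|_1$. The gain in (2.1) is that the active coordinates are not charged.

## 3. Penalized estimation with high dimensional covariates

### 3.1. Penalized estimators

When $A$ is unknown, we consider
$$
Q^L(\beta)=L_n(\beta)+\lambda\|\beta\|_1,\qquad Q^P(\beta)=L_n(\beta)+\sum_{j=1}^pp_\lambda(|\beta_j|).
$$
Minimizing $Q^L$ is a linear program and, after rescaling, is the program studied by Li (2013). In $Q^P$, the penalty is SCAD [Fan and Li (2001)] or MCP [Zhang (2010)], with shape parameter $a>2$ or $a>1$, respectively.

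Both penalties can be written as $p_\lambda(|t|)=\lambda|t|-l_\lambda(t)$, where $l_\lambda$ is convex and differentiable, and
$$
l_\lambda'(t)=\lambda\operatorname{sgn}(t)\ \text{ for }|t|\ge a\lambda,\qquad |l_\lambda'(t)|\le\lambda/2\ \text{ for }|t|\le\lambda/2. \tag{3.1}
$$
Thus $Q^P(\beta)=Q^L(\beta)-\sum_jl_\lambda(\beta_j)$ is a difference of convex functions. On the event (2.1),
$$
Q^L(\beta_0+h)-Q^L(\beta_0)\ge\gamma\|h\|_x+(\lambda-\lambda_0)\|h_{A^c}\|_1+\lambda\sigma'h. \tag{3.2}
$$

### 3.2. Sufficient sample sizes

For the nonconvex penalties, the last term of (3.2) cancels near $\beta_0$.

**Theorem 3.1.** *In the setting of Theorem 2.1, let $\lambda\ge2\lambda_0$ and $\min_{j\in A}|\beta_{0j}|\ge(a+1/2)\lambda$. With probability at least $1-p^{-D}$, $\beta_0$ is the unique minimizer of $Q^P$ on $\{\beta:\|\beta-\beta_0\|_\infty\le\lambda/2\}$.*

For the Lasso, that term must be absorbed by the loss. Since $\sigma'h=E[(x'\sigma)(x'h)]$, its cost is governed by the largest values of $|x'\sigma|$.

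**Condition 3** (Random signs). The support and magnitudes of $\beta_0$ are fixed. The signs $\sigma_j$, $j\in A$, are independent, uniform on $\{-1,1\}$ and independent of the design.

**Theorem 3.2.** *Suppose Conditions 1 and 2 hold, and take $\lambda=2\lambda_0$.*

*(i) If $\gamma^2n\ge C\mu q^2\log p$, then $\beta_0$ is the unique minimizer of $Q^L$ with probability at least $1-p^{-D}$.*

*(ii) If Condition 3 holds, $0<\alpha<1$ and*
$$
\gamma^2n\ge C\mu q\log(8\mu q/\alpha)\log p,
$$
*then the same conclusion holds with probability at least $1-p^{-D}-\alpha$.*

Part (i) is elementary and is included because it turns out to be sharp. Part (ii) improves Li's theorem in three respects. At a fixed confidence level, one factor $\log p$ becomes $\log(8\mu q)$. The errors need not have random signs. The tolerated fraction is any constant below $1/2$, whatever the value of $\mu$.

### 3.3. Necessary sample sizes

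All our lower bounds use the *Walsh design*. Here $p=2^d$, the coordinates are indexed by $u\in\mathbb F_2^d$, and
$$
x_{iu}=\chi_u(z_i)=(-1)^{u\cdot z_i},
$$
where the $z_i$ are independent and uniform on $\mathbb F_2^d$. Condition 1 holds with $\mu=1$. For a subspace $W$ of size $q=2^w$,
$$
q^{-1}\sum_{u\in W}\chi_u(z)=I(z\in W^\perp). \tag{3.3}
$$
Signals carried by subgroups are the classical extremal examples for the uncertainty principle [Donoho and Stark (1989)].

**Theorem 3.3.** *Consider the Walsh design with $q\to\infty$ and $p\ge q^5$, and let $A$ be a subspace. Fix $\rho\in(0,1/2)$. Suppose the errors are nonzero exactly on a fixed set of size $\lceil\rho n\rceil$, and that $(\beta_0,\varepsilon)$ is independent of the design. Assume one of the following:*

*(i) $\sigma_j=1$ for all $j\in A$, and $n=o(q^2\log p)$;*

*(ii) Condition 3 holds, and $n=o(q\log q\log p)$.*

*Then, with probability tending to one, there is no $\lambda\ge0$ for which $\beta_0$ minimizes $Q^L$.*

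**Remark.** Take $p=q^5$ and $\rho$ as small as desired. Part (i) with $n\asymp q^{3/2}$ shows that Li's theorem fails for fixed signs. Part (ii) with $n\asymp q\log^{3/2}p$ and random error signs shows that its factor $\log^2p$ cannot be replaced by $\log p$. Choosing $\lambda$ from the data does not help in either case.

## 4. Minimax and computational limits for arbitrary signals

### 4.1. An estimator based on weighted median regressions

Let $h$ be a unit vector with at most $2q$ nonzero components. Define $T(\beta,h)$ as the smallest minimizer over $t\in\mathbb R$ of
$$
\sum_{i=1}^n|x_i'h|\,|Y_i-x_i'\beta-t\,x_i'h|,
$$
and put $T(\beta,h)=0$ if all $x_i'h$ vanish. Let $\Delta(\beta)=\sup_h|T(\beta,h)|$. We take $\hat\beta$ to be any $q$-sparse vector whose value of $\Delta$ is at most twice the infimum over $q$-sparse vectors. This is a sparse, weighted form of the projection estimator of Maronna and Yohai (1993). We do not claim that it can be computed efficiently.

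Its analysis uses the following bound.

**Lemma 1.** *Suppose Condition 1 holds. Fix $\omega_1,\dots,\omega_n\in\{-1,1\}$ and $0<\delta\le1/2$. If*
$$
n\ge C\,\frac{\log(1/\delta)}{\delta^2}\,\mu q\,\log\frac{\mu q}{\delta}\,\log\frac{ep}{q}, \tag{4.1}
$$
*then, with probability at least $1-p^{-D}$,*
$$
\sup_{\|h\|_2=1,\ \|h\|_1^2\le2q}\ \Bigl|n^{-1}\sum_{i=1}^n\omega_i\{(x_i'h)^2-1\}\Bigr|\le\delta.
$$

With all $\omega_i=1$, this is the restricted isometry property. The best earlier bound known to us is of order $q\log^2q\log p$ [Haviv and Regev (2016)]. The order in (4.1) agrees with the lower bound of Błasiok et al. (2019).

The proof combines the decomposition by magnitude of Bourgain (2014) and Haviv and Regev (2016) with the multiplicative-update coverings of Zhang (2002). It saves a logarithm by charging the updates at all scales to one entropy budget.

**Theorem 4.1.** *Suppose Condition 1 holds, $O$ is a fixed set with $|O|\le(1/2-\gamma)n$, and (4.1) holds with $\delta=\gamma$. With probability at least $1-p^{-D}$, simultaneously for all $q$-sparse $\beta_0$ and all $\varepsilon\in\mathbb R^n$,*
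$$
\|\hat\beta-\beta_0\|_2\le\frac{5\nu}{\sqrt\gamma},\qquad\text{where }\nu^2=n^{-1}\sum_{i\notin O}\varepsilon_i^2.
$$
*Under Condition 2, $\beta_0$ is the unique $q$-sparse minimizer of $\Delta$ on this event.*

### 4.2. Lower bounds

The lower bounds need no adversary. Fix $\rho\in(0,1/2)$, and let the errors be independent of each other and of the Walsh design, with mass function
$$
\varphi(0)=1-\rho,\qquad\varphi(\pm j)=\rho\,2^{-j-1},\quad j=1,2,\dots. \tag{4.2}
$$
For any $\gamma<1/2-\rho$, the set of nonzero errors meets the size bound of Condition 2 with probability tending to one as $n\to\infty$.

Put $g(y)=\varphi(y-1)/\varphi(y)-1$ and $\kappa=\sum_y\varphi(y)g(y)^2$. The constant $\kappa$ is finite and depends only on $\rho$. Let $W$ be a uniformly random subspace of dimension $w$, where $1\le w<d$. Take $\beta_0=\beta_W$, the vector equal to $1/q$ on $W$ and zero elsewhere. Błasiok et al. (2019) used this family to find sparse vectors in the kernel of the design. We say that an estimate $\tilde\beta$ *succeeds* if $\|\tilde\beta-\beta_W\|_2<\|\beta_W\|_2/2$.

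**Theorem 4.2.** *In this model, every estimator succeeds with probability at most*
$$
\frac{n\kappa/q+\log2}{w(d-w)\log2}.
$$
*This tends to zero if $p\to\infty$ and $n=o\{q\log q\log(p/q)\}$.*

Theorems 4.1 and 4.2 match for bounded $\mu$ and fixed $\gamma$. In particular, when $p\ge q^2$, gross errors increase the minimax sample size by a factor of order $\log q$.

For computation we use the statistical query model of Feldman et al. (2017). An algorithm adaptively submits functions $\phi(x,Y)\in[0,1]$. If $E\phi=m$, the oracle $\mathrm{VSTAT}(n)$ may return any number within $\max\{1/n,\sqrt{m(1-m)/n}\}$ of $m$. This is the accuracy of an average of $n$ observations.

**Theorem 4.3.** *In the same model, let $j\ge1$ be an integer and $n\le q^2/(2^{j+1}\kappa)$. There is a valid $\mathrm{VSTAT}(n)$ oracle against which every randomized algorithm making at most $J$ queries succeeds with probability at most*
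$$
2Jq(q^2/p)^j+2^{-w(d-w)}.
$$
*Hence, if $p\ge q^5$ and $J\le p^{D}$, success with probability $1/2$ requires $n\ge c_{\rho,D}\,q^2$.*

**Remark.** Theorems 4.2 and 4.3 remain true if signal and errors are multiplied by any positive constant and independent $N(0,1)$ noise is then added, because the new data and queries can be simulated from the old ones. The error density is then symmetric, bounded, Lipschitz and bounded below at zero, uniformly in the multiplier. The quadratic requirement for efficient statistical query algorithms therefore also applies to median regression with continuous errors.

## 5. Discussion

We have determined the sample sizes needed by the Lasso and by the best estimator under a constant fraction of gross errors. The results also show a limitation of local oracle theorems. If $p=q^5$ and $q\log p\ll n\ll q\log q\log p$, then after rescaling the model of Section 4.2, Theorem 3.1 makes $\beta_0$ a strict local minimizer of $Q^P$ with high probability. Yet by Theorem 4.2, no procedure can locate it.

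Several questions remain. Theorem 4.3 covers statistical query algorithms rather than all polynomial-time algorithms, and it differs from Theorem 3.2(i) by a factor $\log p$. For random signs, we do not know whether a polynomial-time method other than the Lasso attains $q\log p$. We have not treated Li's second problem, which concerns more general designs and random supports.

## Appendix

Below, $C$ may change from line to line. The $r_i$ are independent random signs, independent of the design. We write $\|\xi\|_{L^k}=(E|\xi|^k)^{1/k}$ and fix $k=\lceil(D+2)\log p\rceil$, so that $k\ge2$ and $e^k\ge p^2\ge\mu q$.

We use three standard inequalities. For independent $\xi_i$ and a bounded set $\mathcal T\subset\mathbb R^n$,
$$
\Bigl\|\sup_f\Bigl|\sum_i\{f_i(\xi_i)-Ef_i(\xi_i)\}\Bigr|\Bigr\|_{L^k}\le2\Bigl\|\sup_f\Bigl|\sum_ir_if_i(\xi_i)\Bigr|\Bigr\|_{L^k},
$$
$$
\Bigl\|\sup_{t\in\mathcal T}\Bigl|\sum_ir_i|t_i|\Bigr|\Bigr\|_{L^k}\le2\Bigl\|\sup_{t\in\mathcal T}\Bigl|\sum_ir_it_i\Bigr|\Bigr\|_{L^k}.
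$$
These are symmetrization and contraction [Ledoux and Talagrand (1991), Lemma 6.3 and Theorem 4.12]. If the $\xi_i$ are centered and bounded by $b$, Bernstein's inequality gives
$$
\Bigl\|\sum_i\xi_i\Bigr\|_{L^k}\le C\Bigl\{\Bigl(k\sum_iE\xi_i^2\Bigr)^{1/2}+kb\Bigr\}.
$$

### A.1. Proof for Section 2

Since $h_j=E[x_j(x'h)]$, we have $\|h\|_\infty\le\sqrt\mu\,\|h\|_x$. Hence $\|\cdot\|_x$ is a norm, and
$$
|x'h|\le\sqrt\mu\,\|h\|_1\le\mu q\|h\|_x+\sqrt\mu\,\|h_{A^c}\|_1. \tag{A.1}
$$

**Proof of Theorem 2.1.** Let $\omega_i=-1$ for $i\in O$ and $\omega_i=1$ otherwise. Then $n^{-1}\sum_i\omega_i\ge2\gamma$, and the triangle inequality gives
$$
L_n(\beta_0+h)-L_n(\beta_0)\ge n^{-1}\sum_i\omega_i|x_i'h|.
$$
Define
$$
\mathcal B=\{h:\gamma\|h\|_x+\lambda_0\|h_{A^c}\|_1\le1\},\qquad Z=\sup_{h\in\mathcal B}\Bigl|n^{-1}\sum_i\omega_i(|x_i'h|-\|h\|_x)\Bigr|.
$$
By homogeneity, $Z\le1$ implies (2.1).

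Let $N=n^{-1}\sum_ir_ix_i$. Symmetrization and contraction give $\|Z\|_{L^k}\le4\|\sup_{\mathcal B}|N'h|\|_{L^k}$. By isotropy,
$$
N'h=E_x[(x'N_A)(x'h)]+N'h_{A^c}, \tag{A.2}
$$
where $E_x$ integrates over an independent copy $x$.

Write $\lambda_0=C_1\sqrt{k/n}$ and $R=\gamma^2n/(\mu qk)$. By the choice of $C_0$ and the sample size condition, we may take $C_1$ and $R$ larger than any given absolute constant.

*Inactive directions.* Since $n\ge\mu k$, Bernstein's inequality gives $\|N_j\|_{L^k}\le C\sqrt{k/n}$. As $p^{1/k}\le e$, the same bound holds for $\|N\|_\infty$. The supremum over $\mathcal B$ of the second term in (A.2) thus has $L^k$ norm at most $C/C_1$.

*Active directions.* For fixed $x$, the variables $r_ix_i'x_A$ are bounded by $\mu q$ and have variance $\|x_A\|_2^2\le\mu q$. Bernstein's inequality and Fubini's theorem give
$$
(E\,E_x|x'N_A|^k)^{1/k}\le C\gamma R^{-1/2}.
$$
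For $h\in\mathcal B$, we have $E_x|x'h|\le1/\gamma$, and (A.1) gives
$$
|x'h|\le\max\{\mu q/\gamma,\ \sqrt\mu/\lambda_0\}\le\mu q\sqrt R/\gamma.
$$
With $k'=k/(k-1)$, it follows that
$$
(E_x|x'h|^{k'})^{1/k'}\le\gamma^{-1}(\mu q\sqrt R)^{1/k}\le eR^{1/4}/\gamma.
$$
By Hölder's inequality, the supremum of the first term in (A.2) has $L^k$ norm at most $CR^{-1/4}$.

Altogether, $\|Z\|_{L^k}\le C(C_1^{-1}+R^{-1/4})\le1/e$. Markov's inequality gives $P(Z>1)\le e^{-k}\le p^{-D}$. ∎

### A.2. Proofs for Section 3

**Proof of Theorem 3.1.** If $\|h\|_\infty\le\lambda/2$, then (3.1) and the condition on the signal give
$$
\sum_j\{l_\lambda(\beta_{0j}+h_j)-l_\lambda(\beta_{0j})\}\le\lambda\sigma'h+(\lambda/2)\|h_{A^c}\|_1.
$$
Subtracting this from (3.2) leaves $Q^P(\beta_0+h)-Q^P(\beta_0)\ge\gamma\|h\|_x$, which is positive for $h\ne0$. ∎

**Proof of Theorem 3.2.** For (i), use $|\sigma'h|\le q\sqrt\mu\,\|h\|_x$ in (3.2). The sample size condition ensures that $\lambda q\sqrt\mu<\gamma$.

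For (ii), put
$$
\ell=\log(8\mu q/\alpha),\qquad t=\sqrt{2\mu q\ell},\qquad\Gamma=E_x(|x'\sigma|-t)_+.
$$
Hoeffding's inequality, applied to the signs for fixed $x$, gives
$$
E\Gamma\le\int_t^\infty2e^{-u^2/(2\mu q)}\,du\le(t/\ell)e^{-\ell}.
$$
So $\Gamma\le t/(8\mu q\ell)$ with probability at least $1-\alpha$. On that event, isotropy and (A.1) give, for every $h$,
$$
|\sigma'h|\le(t+\mu q\Gamma)\|h\|_x+\sqrt\mu\,\Gamma\|h_{A^c}\|_1\le2t\|h\|_x+\tfrac14\|h_{A^c}\|_1.
$$
The right side of (3.2) is then at least $(\gamma-2t\lambda)\|h\|_x$. The sample size condition ensures that $2t\lambda<\gamma$. ∎

**Proof of Theorem 3.3.** Let $O$ be the support of $\varepsilon$ and $n_0=|O|$. If $\beta_0$ minimizes $Q^L$, then zero belongs to its subdifferential. So there is $\psi\in[-1,1]^n$, with $\psi_i=\operatorname{sgn}(\varepsilon_i)$ on $O$, such that
$$
\Bigl|\sum_i\psi_i\chi_u(z_i)\Bigr|\le n\lambda\ \text{ for all }u,\qquad\sum_i\psi_i\chi_u(z_i)=n\lambda\sigma_u\ \text{ for }u\in A. \tag{A.3}
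$$
We derive incompatible bounds on $\lambda$. The events involved depend neither on $\lambda$ nor on the free components of $\psi$.

*Step 1: $\lambda$ must be large.* Condition on $(\beta_0,\varepsilon)$. Put $b=\min\{n_0,\lfloor d/7\rfloor\}$ and
$$
U=\Bigl\{u\ne0:\sum_{i\in O}\operatorname{sgn}(\varepsilon_i)\chi_u(z_i)\ge\sqrt{n_0b/8}\Bigr\}.
$$
For $u\ne0$, the summands are independent random signs. Split $O$ into $b$ blocks, each of size at least $n_0/(2b)$. By the Paley–Zygmund inequality and symmetry, a sum of $m$ random signs is at least $\sqrt m/2$ with probability at least $3/32$. Hence
$$
P(u\in U)\ge(3/32)^b\ge p^{-1/2}.
$$
Columns with distinct nonzero indices are pairwise independent. Chebyshev's inequality therefore gives $|U|\ge\sqrt p/4$ with probability tending to one.

Averaging the first part of (A.3) over $u\in U$ yields
$$
n\lambda\ge\sqrt{n_0b/8}-\sum_{i\notin O}\Bigl||U|^{-1}\sum_{u\in U}\chi_u(z_i)\Bigr|.
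$$
The set $U$ is independent of $\{z_i:i\notin O\}$. By orthonormality, the last sum has conditional mean at most $n|U|^{-1/2}\le2np^{-1/4}$. This is $o(\sqrt n)$, because $n=o(q^2\log p)=o(\sqrt p)$. With probability tending to one, (A.3) thus forces
$$
\lambda\ge c_\rho\min\{1,\sqrt{\log p/n}\}. \tag{A.4}
$$

*Step 2: $\lambda$ must be small.* Let
$$
\Lambda=\max_{v\in\mathbb F_2^d}\Bigl|\sum_{u\in A}\sigma_u\chi_u(v)\Bigr|,
$$
and choose a maximizer $v$ as a function of $\sigma$. Multiply the second part of (A.3) by $\chi_u(v)$ and sum over $u\in A$. By (3.3),
$$
n\lambda\Lambda\le q\,\#\{i:z_i+v\in A^\perp\}.
$$
The right side has mean $n$, so $\lambda\Lambda\le O_p(1)$.

In case (i), $\Lambda=q$. In case (ii), we use the theorem of Rodier (2006): the largest absolute Walsh sum of a uniformly random $\pm1$ function on $\mathbb F_2^w$, divided by $\sqrt{2q\log q}$, tends to one in probability. In both cases, $\Lambda\min\{1,\sqrt{\log p/n}\}\to\infty$ in probability. This contradicts (A.4) with probability tending to one. ∎

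### A.3. Proofs for Section 4

**Proof of Lemma 1.** Let $\mathcal T=\{h:\|h\|_2=1,\ \|h\|_1^2\le2q\}$ and $H=\log(4p/q)$. By (4.1), we may assume $n\ge3H$.

In Steps 1–3 the design is fixed. Put $a_i=x_i/\sqrt\mu$, so that $\|a_i\|_\infty\le1$. For $h\in\mathcal T$, put $b=h/\sqrt{2q}$ and $y_i=a_i'b$.

*Step 1: approximation with one entropy budget.* Define a distribution $\pi$ on the $2p$ vectors $\pm e_j$ by placing mass $|b_j|$ on $\operatorname{sgn}(b_j)e_j$ and spreading the remaining mass uniformly. Its mean is $b$, and $\sum_v\pi(v)^2\le2\|b\|_2^2+1/p\le2/q$. By Jensen's inequality,
$$
\mathrm{KL}(\pi\,\|\,\text{uniform})\le\log\Bigl\{2p\sum_v\pi(v)^2\Bigr\}\le H.
$$

Start from the uniform distribution $\tilde\pi$, and write $\tilde b$ for its current mean. Run phases $s=0,1,\dots$ with $t_s=2^{-s}$. In phase $s$, as long as some $i$ has $|a_i'(b-\tilde b)|>t_s$, take the first such $i$. Let $\zeta$ be the sign of $a_i'(b-\tilde b)$, multiply $\tilde\pi(v)$ by $\exp(t_s\zeta a_i'v)$, and renormalize.

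By Hoeffding's lemma, this update changes $\mathrm{KL}(\pi\|\tilde\pi)$ by
$$
-t_s\zeta a_i'b+\log E_{\tilde\pi}e^{t_s\zeta a_i'v}\le-t_s|a_i'(b-\tilde b)|+t_s^2/2\le-t_s^2/2.
$$
Divergence is nonnegative, so every phase ends. If phase $s$ makes $K_s$ updates and ends with mean $b_s$, then
$$
\max_i|a_i'b_s-y_i|\le t_s,\qquad\sum_{s\ge0}K_st_s^2\le2H. \tag{A.5}
$$

*Step 2: decomposition of the squares.* Let $s(i)$ be the first $s$ with $|a_i'b_s|\ge2t_s$. It is at least one, and it is infinite exactly when $y_i=0$. Otherwise (A.5) gives
$$
t_{s(i)}\le|y_i|\le6t_{s(i)}.
$$
For an integer $M\ge1$, define
$$
f_s(i)=\begin{cases}(a_i'b_s)^2,&s=s(i),\\(a_i'b_s)^2-(a_i'b_{s-1})^2,&s(i)<s\le s(i)+M,\\0,&\text{otherwise.}\end{cases}
$$
For $s\ge s(i)$, we have $|a_i'b_s|\le2|y_i|$. The first case is therefore at most $7t_s\cdot2|y_i|$, and the second is at most $3t_s\cdot4|y_i|$ in absolute value. Since the sum over $s$ telescopes,
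$$
\sum_s\frac{\|f_s\|_2^2}{t_s^2}\le196(M+1)\|y\|_2^2,\qquad\Bigl|y_i^2-\sum_sf_s(i)\Bigr|\le3\cdot2^{-M}y_i^2. \tag{A.6}
$$

*Step 3: a weighted union bound.* The *record* of a phase is the vector in $\{0,1,\dots\}^{2n}$ counting the uses of each pair $(i,\zeta)$. Updates commute, so the records of phases $0,\dots,s$ determine $b_0,\dots,b_s$, and hence $f_s$.

Give a record with $K_s$ updates the cost $c_s=K_s\log(n/H)+5H$. Summing over all possible records of one phase,
$$
\sum e^{-c_s}=e^{-5H}(1-H/n)^{-2n}\le e^{-H}\le1/4.
$$
The weights $e^{-(c_0+\dots+c_s)}$, summed over all $s$ and all sequences of records, therefore total at most one. By Hoeffding's inequality, with probability at least $1-2e^{-u}$,
$$
\Bigl|\sum_ir_if_s(i)\Bigr|\le\|f_s\|_2\sqrt{2(c_0+\dots+c_s+u)}\qquad\text{for all }s\text{ and all }h\in\mathcal T.
$$
By (A.5),
$$
\sum_st_s^2(c_0+\dots+c_s+u)=\frac43\Bigl(\sum_st_s^2c_s+u\Bigr)\le C\{H\log(n/H)+u\}.
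$$
The Cauchy–Schwarz inequality over $s$ and (A.6) now give, on the same event,
$$
\Bigl|\sum_ir_iy_i^2\Bigr|\le3\cdot2^{-M}\|y\|_2^2+C\|y\|_2\sqrt{M\{H\log(n/H)+u\}}. \tag{A.7}
$$

*Step 4: conclusion.* Let $Z_\omega$ be the supremum in the lemma, and let $Z_+$ be its value when all $\omega_i=1$. We have $(x_i'h)^2=2\mu q\,y_i^2$ and $n^{-1}\sum_i(x_i'h)^2\le1+Z_+$. Integrating the tail bound (A.7) and using symmetrization,
$$
\|Z_\omega\|_{L^k}\le2\eta(1+\|Z_+\|_{L^k}),\qquad\eta=3\cdot2^{-M}+C\Bigl[\frac{M\mu q\{H\log(n/H)+k\}}{n}\Bigr]^{1/2}.
$$

Take $M=\lceil\log_2(72/\delta)\rceil$ and $B=M\mu q/\delta^2$. Condition (4.1) makes $n/H$ at least a large multiple of $B\log B$. Also, $k\le CH\log(2q)$. Hence $\eta\le\delta/12$.

Applying the display first to the bounded variable $Z_+$ gives $\|Z_+\|_{L^k}\le1$. It then gives $\|Z_\omega\|_{L^k}\le\delta/3$, and Markov's inequality completes the proof. ∎

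**Proof of Theorem 4.1.** Apply Lemma 1 with $\delta=\gamma$, taking $\omega_i=-1$ on $O$ and $\omega_i=1$ elsewhere. On the resulting event, every $2q$-sparse unit vector $h$ satisfies
$$
\sum_{i\notin O}(x_i'h)^2-\sum_{i\in O}(x_i'h)^2\ge\gamma n. \tag{A.8}
$$

The number $T(\beta_0,h)$ is a weighted median of the ratios $\varepsilon_i/(x_i'h)$, with weights $(x_i'h)^2$. Let $t>\nu\sqrt{2/\gamma}$. The indices $i\notin O$ with $|\varepsilon_i|>t|x_i'h|$ have total weight at most $n\nu^2/t^2<\gamma n/2$. By (A.8), ratios in $[-t,t]$ carry more than half of the weight. Thus $\Delta(\beta_0)\le\nu\sqrt{2/\gamma}$.

For a $q$-sparse $\beta\ne\beta_0$, take $h=(\beta_0-\beta)/\|\beta_0-\beta\|_2$. Then $T(\beta,h)=T(\beta_0,h)+\|\beta-\beta_0\|_2$, so
$$
\|\beta-\beta_0\|_2\le\Delta(\beta)+\Delta(\beta_0).
$$
For $\beta=\hat\beta$, the right side is at most $3\Delta(\beta_0)\le5\nu/\sqrt\gamma$. If $\nu=0$, then $\Delta(\beta_0)=0$, while $\Delta(\beta)>0$ for every other $q$-sparse $\beta$. ∎

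**Proof of Theorem 4.2.** Let $P_0$ and $P_W$ be the laws of $(z,Y)$ under the coefficient vectors $0$ and $\beta_W$. Put $F_W(z)=I(z\in W^\perp)$. By (3.3),
$$
\frac{dP_W}{dP_0}=1+F_W(z)g(Y).
$$
Under $P_0$, the variables $z$ and $Y$ are independent. Since $EF_WF_{W'}=1/|W+W'|$,
$$
E_0[F_WF_{W'}g^2]=\kappa\,|W\cap W'|/q^2. \tag{A.9}
$$
In particular, $\mathrm{KL}(P_W\|P_0)\le\chi^2(P_W\|P_0)=\kappa/q$. The mutual information between $W$ and the sample is therefore at most $n\kappa/q$.

Counting graphs of linear maps shows that there are at least $2^{w(d-w)}$ subspaces. Distinct subspaces share at most $q/2$ elements, so $\|\beta_W-\beta_{W'}\|_2\ge q^{-1/2}=\|\beta_W\|_2$. An estimate can thus succeed for at most one $W$. Fano's inequality gives the bound. ∎

**Proof of Theorem 4.3.** We use the average correlation argument of Feldman et al. (2017). The oracle returns $E_0\phi$ whenever this is a valid answer under $P_W$, and returns $E_W\phi$ otherwise.

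Fix a query, and write $m_0=E_0\phi$ and $m_W=E_W\phi$. If $m_0$ is not a valid answer, then both $|m_W-m_0|$ and $m_W(1-m_W)$ are less than $n(m_W-m_0)^2$. Consequently
$$
\operatorname{Var}_0(\phi)\le m_0(1-m_0)\le m_W(1-m_W)+|m_W-m_0|\le2n(m_W-m_0)^2.
$$
The variance is positive in this case, because $P_W$ is absolutely continuous with respect to $P_0$.

Let $\mathcal A$ be the set of such $W$ with $m_W>m_0$, and suppose it contains a fraction $\theta>0$ of all subspaces. Average the identity $m_W-m_0=E_0[(\phi-m_0)F_Wg]$ over $\mathcal A$. The Cauchy–Schwarz inequality and (A.9) give
$$
|\mathcal A|^{-2}\sum_{W,W'\in\mathcal A}|W\cap W'|\ge\frac{q^2}{2n\kappa}\ge2^j. \tag{A.10}
$$

A fixed $W$ contains at most $q^j$ linearly independent $j$-tuples. Each lies in a uniformly random $W'$ with probability at most $(q/p)^j$. Hence $P\{\dim(W\cap W')\ge j\}\le(q^2/p)^j$, and the left side of (A.10) is at most
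$$
2^{j-1}+q(q^2/p)^j/\theta.
$$
It follows that $\theta\le q(q^2/p)^j$. The same bound holds for the subspaces with $m_W<m_0$.

Now fix the internal randomness of the algorithm, and run it with every query answered by $E_0\phi$. Outside a fraction $2Jq(q^2/p)^j$ of the subspaces, this is also its run against the oracle for $P_W$. The output of this run succeeds for at most one subspace. Averaging over the internal randomness proves the bound.

If $p\ge q^5$ and $J\le p^D$, the first term is at most $2p^{D-2j/5}$. Taking $j=\lceil5(D+1)/2\rceil$ gives the last assertion. ∎
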